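\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\thepart}{\Roman{part}}
\newcommand{\RR}{\mathbf R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Length}{\operatorname{Length}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title[Planar domains in intrinsic balls]{Embedded minimal planar domains in intrinsic balls; the Calabi--Yau conjecture for finite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the lamination and no mixing theorems of Colding and Minicozzi for embedded minimal planar domains with intrinsic balls in place of extrinsic ones. No properness is assumed. The main step is to show that the necks of such a surface never branch.

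As a consequence, every complete embedded minimal surface in $\RR^3$ with finite genus and compact boundary is proper. This was known when the surface has countably many ends.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

In \cite{CM5}, Colding and Minicozzi determined what happens to a sequence of embedded minimal planar domains when the curvature blows up. The limit is a lamination by parallel planes. The blow up is caused either by double spiral staircases, as for rescaled helicoids, or by small necks, as for rescaled catenoids, but never by both. Their surfaces are compact, with boundary in spheres $\partial B_{R_i}$ where $R_i\to\infty$. This allows the surfaces to be used as barriers. It is also a form of properness, so it is exactly what one does not know about a complete embedded surface. For disks, the hypothesis was removed in \cite{CM6}. Here we remove it for all planar domains.

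Throughout, \emph{embedded} means injectively immersed, and a surface is \emph{planar} if each of its components is a domain in the sphere. Extrinsic and intrinsic balls are written $B_r$ and $\cB_r$. For $x$ in a minimal surface $M\subset\RR^3$:
\begin{itemize}
\item $\varrho(x)$ is the supremum of the $r$ such that $\overline{\cB_r(x)}$ is compact and misses $\partial M$.
\item $I(x)$ is half the infimum of the lengths of the non-contractible loops at $x$.
\end{itemize}
The function $I$ is $1$-Lipschitz, and is the injectivity radius where $I<\varrho$. As in \cite{CM5}, a sequence is \emph{ULSC} (uniformly locally simply connected) if, over each compact subset of $\RR^3$, the components of its intersections with balls of some fixed radius are disks.

\begin{Thm}\label{t:lam}
Let $M_i\subset\RR^3$ be embedded minimal planar surfaces, and let $\Sigma_i\subset M_i$ be subsets with $\inf_{\Sigma_i}\varrho\to\infty$. If
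\[
\sup_{B_1\cap\Sigma_i}|A|^2\to\infty ,
\]
then, after passing to a subsequence and rotating, one of the following holds.
\begin{enumerate}
\item[(ulsc)] There are $R_i\to\infty$ and compact connected domains $\Sigma_i'\subset M_i$ with $\partial\Sigma_i'\subset\partial B_{R_i}$, such that $B_r\cap\Sigma_i\subset\Sigma_i'$ for each $r$ and all large $i$. The $\Sigma_i'$ are ULSC and converge to the foliation by horizontal planes away from one or two vertical lines.
\item[(neck)] Every bounded sequence $x_i\in\Sigma_i$ has a subsequence, converging to a point $p$, for which there are graphs $G_i\subset M_i$ with $\dist_{M_i}(x_i,G_i)\to0$ that converge smoothly to the plane $\{x_3=x_3(p)\}$ with at most two points removed. If $|A|(x_i)\to\infty$, then $I(x_i)\to0$.
\end{enumerate}
\end{Thm}

In both cases, the limit lies in a union of parallel planes, and the tangent planes become horizontal away from the set where the curvature blows up. The setting of \cite{CM5} is the special case $\partial M_i\subset\partial B_{R_i}$ and $\Sigma_i=B_{R_i/2}\cap M_i$. In Theorem \ref{t:lam}, $\Sigma_i$ may instead be an intrinsic ball, and $\partial M_i$ is allowed to enter a fixed compact set.

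Our second theorem is the embedded Calabi--Yau conjecture for finite genus, in the form stated by Meeks, P\'erez and Ros \cite[conjecture 1.1]{MPR5}.

\begin{Thm}\label{t:cy}
Every complete, connected, embedded minimal surface in $\RR^3$ with finite genus and compact (possibly empty) boundary is proper.
\end{Thm}

Properness was proven for finite topology in \cite{CM6} and for positive injectivity radius in \cite{MR2}. The best previous result for finite genus is that of \cite{MPR5}, which covers countably many ends. The case left open was that of uncountably many ends, for instance the sphere minus a Cantor set. We use \cite{MPR5}; what we add is that this case does not occur. With the classification completed in \cite{MPR1}, we get:

\begin{Cor}
A complete, connected, embedded minimal surface of genus zero in $\RR^3$ without boundary is a plane, a helicoid, a catenoid, or a Riemann example.
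\end{Cor}

Both theorems come from a scale-invariant structure theorem, for which we need three definitions. The constant $C_0$ below is universal; see Lemma \ref{l:neck}.
\begin{itemize}
\item A \emph{neck} is a simple closed curve $\gamma$ with
\[
|\Flux(\gamma)|\ge\tfrac13\Length(\gamma)\quad\text{and}\quad\Length(\gamma)\le C_0\min_\gamma I .
\]
Here the flux is the integral of the unit conormal.
\item A \emph{tripod} consists of three disjoint necks in one component of $M$, none of which separates the other two. Its \emph{size} is the intrinsic diameter of their union.
\item A point $y$ with $r=I(y)<\infty$ is an \emph{$\epsilon$-sheet point} if it lies on a graph in $M$ with gradient at most $\epsilon$ over the following domain: a round disk of radius at least $r/\epsilon$ centered at $y$, with at most two disjoint round holes of radius at most $\epsilon r$.
\end{itemize}
A hole bounded by a contractible curve can be filled in, by Rad\'o's theorem. So we always take the holes to be non-contractible.

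\begin{Thm}\label{t:str}
Given $K\ge1$ and $\epsilon>0$, there exist $\delta>0$ and $R$ so that the following hold at each point $y$ of any embedded minimal planar surface.
\begin{enumerate}
\item No tripod through $y$ has size less than $\varrho(y)/R$.
\item If $I(y)<\varrho(y)/R$, then either $y$ is an $\epsilon$-sheet point or $I\ge\delta\,I(y)$ on $\cB_{KI(y)}(y)$.
\end{enumerate}
\end{Thm}

Theorems \ref{t:lam} and \ref{t:str} are for genus zero. We do not prove an intrinsic version of the positive genus compactness results of \cite{CM5}, and Theorem \ref{t:cy} does not need one.

\subsection{Outline of the paper and of the proofs}

Part \ref{p:old} states the results that we quote. Part \ref{p:lim} defines an intrinsic limit of a sequence of surfaces and describes it when the injectivity radius does not go to zero.

Theorem \ref{t:str} is proven by looking at an almost smallest counterexample, in the manner of Perelman's canonical neighborhood theorem \cite{Pe}. At smaller scales there are then no tripods, so each sheet has isolated holes. In Part \ref{p:thin}, we use this to follow the two sheets that leave a small neck out to the unit scale. They stay close together, so their limit is stable, and hence a plane. This replaces the stable barriers of \cite{CM5}. We then show that everything in the limit is flat. In Part \ref{p:end}, a linking argument rules out a tripod at the unit scale, and the main theorems follow.

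Several ideas are borrowed. Blowing up on the scale of topology comes from \cite{CM5} and \cite{MPR3}. The use of points that are close in space but far apart in the surface comes from \cite{CM6}. The holonomy argument in Proposition \ref{p:spiral} and the flux argument in Proposition \ref{p:flat} are adapted from \cite{CM5}. Lemma \ref{l:conn} is essentially due to Meeks and Rosenberg \cite{MR1}.

\part{Earlier results}\label{p:old}

\section{Disks and ULSC sequences}

\begin{enumerate}
\item[(D1)] \cite[proposition 1.1, theorem 0.5]{CM6}. There are $\delta_1,C>0$ with the following property. Suppose that $\cB_R(x)$ lies in the interior of an embedded minimal disk $\Sigma$. Then the component of $B_{\delta_1R}(x)\cap\Sigma$ through $x$ lies in $\cB_{R/2}(x)$. If also $\sup_{\cB_{r}(x)}|A|>1/r$ with $r<R/2$, then $\dist_\Sigma(x,y)\le C(|x-y|+r)$ on $\cB_{R/2}(x)$.

\item[(D2)] \cite[corollary 0.4]{CM4}. There are $c>1$ and $\epsilon_1>0$ with the following property. If two disjoint embedded minimal disks in $B_{cr}$ have boundary in $\partial B_{cr}$ and both meet $B_{\epsilon_1r}$, then $|A|\le1/r$ on their components in $B_r$ that meet $B_{\epsilon_1r}$.

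\item[(D3)] \cite[theorem 5.8]{CM2}, \cite[corollary I.1.9, proposition II.1.3]{CM4}; see \cite[lemma II.2.3]{CM5}. Let $\Delta_i\subset B_r$ be embedded minimal disks with $\partial\Delta_i\subset\partial B_r$ and with curvature blowing up at $0$. For a subsequence, there is a smooth minimal graph $\Gamma$ through $0$, of size a fixed multiple of $r$, such that the following holds near $0$. Outside a double cone about the normal of $\Gamma$ and outside shrinking balls, $\Delta_i$ consists of two multi-valued graphs that spiral together from below $\Gamma$ to above it. Their sheets converge to $\Gamma\setminus\{0\}$ with infinite multiplicity.

\item[(D4)] \cite[theorem 0.1]{CM4}, \cite[theorem 0.9]{CM5}. Let $\Sigma_i\subset B_{R_i}$ be a ULSC sequence of compact embedded minimal planar domains with $\partial\Sigma_i\subset\partial B_{R_i}$ and $R_i\to\infty$. If the curvature blows up at some point, then a subsequence converges to a foliation by parallel planes away from one or two orthogonal lines, called \emph{columns}. Away from the columns, $\Sigma_i$ consists of two multi-valued graphs. There is one column if the surfaces are disks in expanding balls. Otherwise there are two, of opposite handedness, and the sheets close up around the pair.

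\item[(D5)] \cite{Me}. If a ULSC sequence of embedded minimal surfaces converges in an open set to a minimal foliation away from a transverse Lipschitz curve, along which the curvature blows up, then this curve is $C^{1,1}$ and orthogonal to the leaves.
\end{enumerate}

\section{Complete surfaces and laminations}

\begin{enumerate}
\item[(G1)] \cite{Co,LR,MR1,MPR1}. A connected properly embedded minimal planar domain without boundary is a plane, a helicoid, a catenoid, or a Riemann example. Two disjoint properly embedded minimal surfaces without boundary are flat \cite{HM}.

\item[(G2)] \cite[theorem 1.1]{MPR2}. A minimal lamination of $B_r\setminus\{0\}$ with $|A|\le C/|x|$ extends to a minimal lamination of $B_r$.

\item[(G3)] \cite[theorem 1.4, items 6 and 7, for a constant sequence]{MPR4}. Let $Z$ be finite, and let $L$ be a connected embedded minimal surface of finite genus in $\RR^3\setminus Z$. Suppose that the curvature of $L$ is locally bounded in $\RR^3\setminus Z$ and that every divergent path of finite length in $L$ tends to $Z$. Then the closure of $L$ is a smooth properly embedded surface.

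\item[(G4)] \cite[theorems 1.3 and 3.3]{MPR5}. Theorem \ref{t:cy} holds for surfaces with countably many ends.

\item[(G5)] \cite{CKMR}. A properly immersed minimal surface with non-empty boundary in a half-space is parabolic, i.e., bounded harmonic functions are determined by their boundary values. If it has compact boundary and lies in a slab, then it has quadratic area growth. A connected properly embedded minimal surface with compact boundary has countably many ends.

\item[(G6)] A two-sided stable minimal surface satisfies $|A|\le C_1/\varrho$ for a universal $C_1$ \cite{Sc}; in particular, it is a plane if it is complete. A positive Jacobi field on the complement of a closed discrete set implies stability. A compact domain is stable if it has a stable cover with abelian deck group \cite[appendix B]{CM5}.
\end{enumerate}

\part{The intrinsic limit and the ULSC case}\label{p:lim}

\section{The limit space}\label{s:X}

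Fix a free ultrafilter on the positive integers. Limits in $i$ are taken along it, and ``for large $i$'' means for all $i$ in one of its sets. Any countably many such limits are realized along a subsequence, so the results of Part \ref{p:old} apply.

Let $M_i$ be embedded minimal planar surfaces, and let $U_i\subset M_i$ be subsets. Consider the sequences $x_i\in M_i$ that are bounded in $\RR^3$, have $\varrho(x_i)\to\infty$, and satisfy $\cB_r(x_i)\subset U_i$ for each $r$ and large $i$. Set
\[
d(x,y)=\lim\dist_{M_i}(x_i,y_i)\in[0,\infty],
\]
and identify sequences at distance zero. We call the result $X$. Its \emph{components}, the classes of points at finite distance, are complete geodesic spaces. Every path in $X$ is a uniform limit of paths in the $M_i$.

The maps $\phi(x)=\lim x_i\in\RR^3$ and $I(x)=\lim I(x_i)$ are $1$-Lipschitz, and we say that $x$ lies \emph{over} $\phi(x)$. If $x^k\in X$ and $\phi(x^k)\to p$, then a diagonal sequence gives a point over $p$. We use such diagonal arguments freely.

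A point $x\in X$ is \emph{thin} if $I(x)=0$, and \emph{thick} otherwise. A thick point is \emph{regular} if the curvature stays bounded on $\cB_r(x_i)$ for some $r>0$, and is a \emph{spiral point} otherwise. Thin and spiral points correspond to $\mathcal S_{neck}$ and $\mathcal S_{ulsc}$ in \cite{CM5}.

The regular points form an open set, whose connected components we call \emph{leaves}. On each leaf, $\phi$ is a minimal immersion. Each compact domain in a leaf is a smooth multiplicity one limit of domains in the $M_i$. In particular, leaves are planar. An \emph{exit} of a leaf is the limit in $X$ of a divergent path of finite length in that leaf. It is either thin or a spiral point. Two distinct regular points with the same image are \emph{twins}.

We record three facts.

\begin{enumerate}
\item[(X1)] Leaves do not cross, since the $M_i$ are embedded. So twins have the same germ in $\RR^3$, and the image of a leaf is an injectively immersed surface. Continuing a pair of twins along common paths in $\RR^3$ gives a connected two-sided surface $\cP$ of pairs. By the Harnack inequality, the normalized separation of the two sheets in $M_i$ converges to a positive Jacobi field on $\cP$. Hence $\cP$ is stable.

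\item[(X2)] No other thick point has the same image as a spiral point. This follows from (D1) and (D2).

\item[(X3)] Let $y$ be a spiral point. By (D1), there are disks $\Delta_i\ni y_i$, contained in small intrinsic balls, to which (D3) applies. Write $\Gamma_y$ for the graph. Each point of $\Gamma_y\setminus\{\phi(y)\}$ has infinitely many regular points over it. No closed curve of regular points maps one-to-one onto a small circle about $\phi(y)$ in $\Gamma_y$, since its approximations in $M_i$ would cross the spirals. The spiral points $y'$ near $y$ lie in the cone and satisfy $d(y,y')\le C|\phi(y)-\phi(y')|$. Their graphs $\Gamma_{y'}$ are disjoint and have a uniform size.
\end{enumerate}

\section{When there are no thin points}

\begin{Pro}\label{p:ulsc}
Suppose that $X$ has no thin points.
\begin{enumerate}
\item If two points in different components have the same image, then both components are planes.
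\item Either every component is a plane or $X$ is connected.
\item Suppose that $X$ is connected and not a plane. Then, for some $R_i\to\infty$, the components of $B_{R_i}\cap M_i$ through a given point of $X$ are compact, ULSC, and have boundary in $\partial B_{R_i}$. They converge either as in (D4), or smoothly with multiplicity one to a helicoid, a catenoid, or a Riemann example.
\end{enumerate}
\end{Pro}

\begin{proof}
By (X2), the two points in (1) are twins, and neither can reach a spiral point as they are continued. So $\cP$ is complete and stable. This gives (1).

Next fix $x\in X$ and $R>|\phi(x)|$. We claim that the component of $B_R\cap M_i$ through $x_i$ has bounded intrinsic diameter. If not, there are paths in $B_R$ that start at $x_i$ and go arbitrarily far in $M_i$. On these paths, we can find two points whose extrinsic distance goes to zero and whose intrinsic distance goes to infinity. By (1), one of them is the center of an almost flat disk of radius $3R$. The path cannot leave this disk without leaving $B_R$, which is a contradiction.

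We can therefore let $R\to\infty$ slowly and get compact domains, which are ULSC by (D1). If the component of $x$ contains a spiral point, then (D4) applies. Otherwise it is a complete leaf. Its curvature is locally bounded in $\RR^3$, by (1) and a diagonal argument. If it is not flat, then it has no twins, by (X1) and (G6). Hence (G3) and (G1) identify it.

Thus the image of each component is a properly embedded surface or all of $\RR^3$. If one component is not a plane, then its image meets the image of any other, by (G1). Now (1) shows that there is no other component.
\end{proof}

If $X$ has no thin points and $I$ is finite somewhere, we call $X$ a \emph{model}. A model is connected, and is a catenoid, a Riemann example, or a foliation with two columns. Following \cite{MPR3}, we call the last a \emph{garage}. Each model has a \emph{top} and a \emph{bottom}: the two ends of the catenoid, the two limit ends of the Riemann example, or the upper and lower parts of the columns. Each also has \emph{standard curves}, which separate the top from the bottom.

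For the catenoid and the Riemann examples, the standard curves are the horizontal circles that foliate them. Consider a circle whose radius $r$ is critical among these, and let $m$ be the speed of the centers as a function of height. The vertical and horizontal parts of its flux have sizes
\[
r\int_0^{2\pi}\frac{d\theta}{\sqrt{1+m^2\cos^2\theta}}
\qquad\text{and}\qquad
r\int_0^{2\pi}\frac{m\cos^2\theta\,d\theta}{\sqrt{1+m^2\cos^2\theta}} .
\]
Using the first when $m\le1$ and the second when $m\ge1$, we get
\begin{equation}\label{e:flux}
|\Flux|\ge\Length/(2\sqrt2)>\Length/3 .
\end{equation}

For a garage, let $D$ be the distance between the columns. By (D4), the following hold on bounded sets. On either side of the vertical plane midway between the columns, $M_i$ is a disk, so $I\ge D/8$. Outside a cylinder about both columns, $M_i$ is a stack of closed graphs $\dots<E_k<E_{k+1}<\cdots$. The standard curve $\sigma_k$ runs from one column to the other on one sheet and returns on the next sheet. By (D1), the two halves can be joined by arcs of length $o(1)$. This curve separates the $E_j$ with $j\le k$ from the others. Its length is $2D+o(1)$. Since the two sheets are oppositely oriented, its flux is $\pm2D\nu+o(1)$, where $\nu$ is a fixed horizontal unit vector. So \eqref{e:flux} holds for $\sigma_k$ too.

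\section{Necks and sheets in the models}

\begin{Lem}\label{l:neck}
There exists $C_0$ so that, if $C_0I(y)<\varrho(y)$ in an embedded minimal planar surface, then $\cB_{C_0I(y)}(y)$ contains a neck of length at most $C_0I(y)$.
\end{Lem}

\begin{proof}
Suppose that this fails for $C_0=i$ at $y_i$. Starting from $y_i$, move repeatedly to a point, within $i/4$ times the current value of $I$, where $I$ is less than half of that value. This stops at a point $y_i'$ within $i\,I(y_i)/2$ of $y_i$. We have $I(y_i')\le I(y_i)$, and $I\ge I(y_i')/2$ on the ball of radius $i\,I(y_i')/4$ about $y_i'$. Take this ball as $U_i$ and rescale so that $I(y'_i)=1$. The limit is a model. A standard curve satisfying \eqref{e:flux} then gives the required neck for large $i$.
\end{proof}

Running the same argument with a slowly growing constant in place of $i$ gives:
\begin{enumerate}
\item[(N)] Each thin point of $X$ is a limit of necks that, rescaled to unit length, converge to a standard curve in a model.
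\end{enumerate}

\begin{Lem}\label{l:modeltripod}
In a model, necks at bounded distance from a base point separate the top from the bottom. In particular, they do not form a tripod.
\end{Lem}

\begin{proof}
The lengths and the fluxes of such necks are bounded above and away from zero. In the catenoid or a Riemann example, a simple closed curve that does not separate the top from the bottom cuts off finitely many planar ends, so it has no flux. The garage is treated in Appendix \ref{a:garage}. Finally, if three disjoint curves in a planar domain all separate two given points, then one of them separates the other two.
\end{proof}

\begin{Lem}\label{l:unif}
Given $\epsilon>0$, there exists $\delta>0$ so that, if $X$ is a model, $y\in X$, and $\inf_XI\le\delta\,I(y)$, then $y_i$ is an $\epsilon$-sheet point for large $i$.
\end{Lem}

\begin{proof}
In a garage, $D\le8\delta I(y)$, and $I(y)$ is at most $CD$ plus the distance from $y$ to the columns. So $y_i$ lies on one of the closed graphs $E_k$, whose hole has radius $O(\delta I(y))$.

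For the other models, suppose that $N_j$ are catenoids or Riemann examples with $I(y^j)=1$ and $\inf I\to0$. It is enough to show that $y^j$ is an $\epsilon/2$-sheet point for large $j$. By Lemma \ref{l:neck}, the flux of the horizontal circles goes to zero. By \eqref{e:flux}, so does the length of the smallest ones. Cut $N_j$ along these, and let $Q_j$ be the piece containing $y^j$. It has one end, and at most two boundary circles, whose total length $\ell_j$ goes to zero. The monotonicity formula with boundary gives, for every ball,
\[
\Area(B_t\cap Q_j)\le\pi t^2+\ell_jt .
\]
Translate $y^j$ to the origin. By Allard's theorem \cite{Al}, $Q_j$ converges to a plane with multiplicity one, smoothly away from at most two points.

It remains to see that $y^j$ does not tend to one of these points. Otherwise the disk $\cB_1(y^j)$, which has area at least $\pi$, would cross a short non-contractible circle about that point. This is impossible, since such a circle has $I\ll1$ along it, and the same argument applies to $\cB_{1/2}(y^j)$, where $I\ge1/2$.
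\end{proof}

\part{When the surfaces are not ULSC}\label{p:thin}

Theorem \ref{t:str} becomes stronger as $K$ increases and $\epsilon$ decreases. So we fix $K\ge10(C_0+C_1+1)$, take $\epsilon$ with $K\epsilon$ below a small universal constant, and let $\delta$ be given by Lemma \ref{l:unif}. A \emph{defect of size $s$} at $y$ is either of the following:
\begin{itemize}
\item A tripod of size $s$ through $y$.
\item The failure of the conclusion in (2) of Theorem \ref{t:str}, where $I(y)=s$.
\end{itemize}
We call $X$ \emph{admissible} if there is no defect of size at most $1$ at any point of $U_i$. Translating, and dilating by factors at least one, preserve this. In this part, $X$ is admissible, and we prove:

\begin{Thm}\label{t:thin}
If $X$ is admissible and has a thin point, then it has no spiral points. After a rotation, $\phi$ maps each leaf isometrically onto a horizontal plane minus a closed discrete set.
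\end{Thm}

\section{Thin points are isolated on each leaf}

Suppose that $z_1,z_2,z_3$ are distinct thin points, and that any two are joined by a path that misses the third. Then the necks given by (N) form a tripod. Therefore:
\begin{enumerate}
\item[(T)] No three such points lie in a set of diameter less than $1$.
\end{enumerate}

Call a thick point $x$ \emph{deep} if $I(x)<1$ and no thin point is at distance less than $KI(x)$ from $x$. If $I(x)<1$ and $x$ is thick but not deep, then admissibility implies that $x_i$ is an $\epsilon$-sheet point for large $i$.

A geodesic loop in a minimal surface has total curvature at least $\pi$ as a space curve. Hence:
\begin{enumerate}
\item[(C)] Within distance $I(x)$ of a deep point $x$, there is either a spiral point or a regular point with $|A|\ge1/I(x)$.
\end{enumerate}

Let $\alpha$ be a path of finite length that is thick except for its endpoint $z$, which is thin. A point is \emph{near the end} of $\alpha$ if short thick paths join it to points arbitrarily late on $\alpha$. The end is \emph{removable} if the tail of $\alpha$ lies in an open subset of a leaf that $\phi$ maps diffeomorphically onto a smooth minimal disk minus the point $\phi(z)$. We then call $z$ a \emph{puncture} of that leaf.

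\begin{Lem}\label{l:rem}
Either the end of $\alpha$ is removable or there are deep points arbitrarily near it.
\end{Lem}

\begin{proof}
Suppose that no point $x$ near the end is deep. Then some geodesic from $x$ of length less than $KI(x)$ reaches a thin point. By (T), if $x$ is near enough to the end, the first thin point on this geodesic is $z$. Thus
\begin{equation}\label{e:comp}
d(x,z)/K\le I(x)\le d(x,z).
\end{equation}

Let $r=I(x)$, and consider the graph through the $\epsilon$-sheet point $x_i$, over the disk of radius $r/\epsilon$. It has a hole, since $I(x)<r/\epsilon$. Points of the graph at distance comparable to $\epsilon r$ from a hole have $I\le C\epsilon r$. In particular, $x$ is at distance at least $r/2$ from the holes. Also, by \eqref{e:comp} at those points, every hole is within $CK\epsilon r$ of $\phi(z)$.

Set $t=|\phi-\phi(z)|$. It follows that $x$ is regular, and that the level curve of $t$ through $x$ is a closed curve. This curve has length at most $(2\pi+CK\epsilon)\,t$, and $|\nabla t|\ge1-CK\epsilon$ along it. These curves sweep out an annulus that contains the tail of $\alpha$ and is proper in a punctured ball about $\phi(z)$. Its area ratios are close to one. So it is stationary across $\phi(z)$, and it is smooth there by Allard's theorem.
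\end{proof}

\begin{Cor}\label{c:cont}
Let $\Gamma$ be a smooth minimal disk with at most one spiral point over it. Suppose that $\alpha$ lies in a leaf that is locally mapped into $\Gamma$ along $\alpha$, and that $\phi(z)\in\Gamma$. Then the end of $\alpha$ is removable.

In particular, if $L$ is a leaf, then any regular point over $\phi(L)$ can be continued along any path in $\phi(L)$, once the punctures are added to its leaf.
\end{Cor}

\begin{proof}
A short thick path from the tail of $\alpha$ stays over $\Gamma$ as long as it is regular. It does not reach the spiral point, which is at positive distance from $z$. So the points near the end are regular and have bounded curvature. By (C), those near enough to the end are not deep. The second claim follows because, by (X2), there is no spiral point over $\phi(L)$.
\end{proof}

\section{Leaves with twins}

\begin{Lem}\label{l:twin}
Suppose that some point of a leaf $L$ has a twin, and set $\Lambda=\phi(L)$.
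\begin{enumerate}
\item[(a)] If the ball of radius $r$ about $x$ in $L$ has compact closure, then $|A|(x)\le C_1/r$.
\item[(b)] If a path in $L$ tends to a spiral point $y$, then its tail lies over $\Gamma_y$. Moreover, $y$ is an exit of the leaf through any regular point over $\Lambda$.
\item[(c)] At most two spiral points are exits of $L$.
\item[(d)] Every path of finite length in $L$ that tends to a thin point has a removable end.
\end{enumerate}
\end{Lem}

\begin{proof}
By Corollary \ref{c:cont}, the surface $\cP$ of (X1) covers $L$ after a discrete set is added to it. So (a) follows from (G6).

\smallskip\noindent\underline{Proof of (b)}. Let $L_0$ be the piece of $L$, over a small ball about $\phi(y)$, that contains the tail of the path. It lies in the limit of the disks $\Delta_i$ of (X3). Suppose that it is not over $\Gamma_y$; then it lies on one side, say above.

Spiral points $y'$ above $\Gamma_y$ cannot accumulate at $y$, since $L_0$ would lie below every $\Gamma_{y'}$ and so be squeezed into $\Gamma_y$. Thus $y$ is the only exit of $L_0$ over a smaller ball. There (a) gives $|A|\le C/|\phi-\phi(y)|$. By (G2), the closure of $\phi(L_0)$ extends to a lamination across $\phi(y)$. The tail of the path lies in a single plaque, which then touches $\Gamma_y$ from above. This contradicts the maximum principle.

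Now continue any regular point over $\Lambda$ along a path in $\Lambda$ that ends at $\phi(y)$ within $\Gamma_y$. We may perturb the path to avoid punctures. The lift tends to a point over $\phi(y)$. If that point were thin, it would be a puncture by Corollary \ref{c:cont}, and a circle about it would contradict (X3). So it is thick, and equals $y$ by (X2).

\smallskip\noindent\underline{Proof of (c)}. Suppose that $y^1,y^2,y^3$ are spiral exits. Join a point of $\Gamma_{y^1}\cap\Lambda$ to their images by three arcs in $\Lambda$ that are otherwise disjoint. By (X3) and (b), this tree has three disjoint lifts, each ending at $y^1$, $y^2$ and $y^3$. So $M_i$ contains three disjoint trees, each of which reaches each of three disjoint disks. A planar surface cannot contain such a copy of $K_{3,3}$.

\smallskip\noindent\underline{Proof of (d)}. By (c), the points near the end of such a path lie in $L$. If $x$ is one of them and is deep, then the ball of radius $KI(x)/2$ about $x$ in $L$ has compact closure. Now (a) contradicts (C), by the choice of $K$. So Lemma \ref{l:rem} applies.
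\end{proof}

We call a leaf a \emph{punctured plane} if $\phi$ maps it isometrically onto a plane minus a closed discrete set, and all of its exits are punctures.

\begin{Pro}\label{p:twin}
Let $x$ and $x'$ be twins. If the leaf of $x$ has no spiral exit, then both leaves are punctured planes. This is the case whenever $x$ and $x'$ cannot be joined by a thick path.
\end{Pro}

\begin{proof}
By (b), a spiral exit of either leaf is an exit of both, and so gives a thick path from $x$ to $x'$. If there is no spiral exit, then (d) shows that both leaves become complete when their punctures are added. Then $\cP$ also becomes complete after adding a discrete set. By (G6) it is a plane. So both completed leaves are complete and flat, hence planes.
\end{proof}

Call a plane a \emph{limit plane} if, outside a closed discrete set, it is covered by images of leaves that lie in it. By (X1), no leaf crosses a limit plane, and any two limit planes are parallel.

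\section{A plane through each thin point}

Let $\sigma$ be a simple closed curve in a planar surface. A \emph{pair at scale $s$} consists of points $x,x'$ on opposite sides of $\sigma$, within intrinsic distance $20s$ of $\sigma$, at which $I\ge s$.

\begin{Lem}\label{l:pair}
There exists $\eta>0$ so that the following holds. Suppose that $\Length(\sigma)\le\eta s$, that $\varrho\ge s/\eta$ on $\sigma$, and that there is no defect of size at most $100s$ within distance $s/\eta$ of $\sigma$. If $(x,x')$ is a pair at scale $s$ with $|x-x'|\le\eta s$, then there is a pair $(y,y')$ at scale $2s$ with
\[
|y-y'|\le\tfrac32\,|x-x'| .
\]
Moreover, $y$ is joined to $x$, and $y'$ to $x'$, by paths of length at most $20s$ on which $I\ge s/200$.
\end{Lem}

\begin{proof}
Suppose not, take $\eta=1/i$, and rescale so that $s=1$. The limit is admissible, and $\sigma$ converges to a thin point. The points $x,x'$ converge to distinct thick points with the same image. These are twins by (X2), and no thick path joins them. By Proposition \ref{p:twin}, their leaves are punctured planes.

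As there is no tripod of size at most $100$, each of the two leaves has at most two punctures within distance $30$ of the given point. None is within distance $1$. So there is a point of the plane at distance at least $3$ from all punctures that is joined to $\phi(x)$ by a path of length at most $19$ staying $1/100$ away from them. Let $y,y'$ lie over this point on the two sheets. On a punctured plane, $I$ is at least the distance to the punctures, so $(y,y')$ is a pair at scale $2$.

The normalized separation of the two sheets converges to a positive harmonic function on a plane minus a discrete set. This function is constant. Hence $|y-y'|\le(1+o(1))|x-x'|$, which is a contradiction.
\end{proof}

\begin{Pro}\label{p:thin}
Suppose that curves $\sigma_i\subset M_i$ shrink to a thin point $z$ and, rescaled to unit length, converge to a standard curve in a model. Then there are two punctured planes, on opposite sides of $\sigma_i$, that have $z$ as a puncture and lie over the same plane. In particular, by (N), there is a limit plane $P_z$ through the image of every thin point $z$.
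\end{Pro}

\begin{proof}
The two ends of the model adjacent to the standard curve are graphs whose separation grows sublinearly. They give a pair with $|x-x'|\le\eta s$ at a scale $s$ that is a large fixed multiple of $\Length(\sigma_i)$.

Apply Lemma \ref{l:pair} repeatedly until the scale is between $1/200$ and $1/100$. Each step multiplies $|x-x'|/s$ by at most $3/4$, and the number of steps goes to infinity. So the final pair converges to twins that no thick path joins, and Proposition \ref{p:twin} applies. The connecting paths of Lemma \ref{l:pair} converge to thick paths of finite length from the twins to $z$. Hence $z$ is a puncture of both leaves.
\end{proof}

\section{A plane through each spiral point}

\begin{Pro}\label{p:spiral}
If $y$ is a spiral point, then $\Gamma_y$ lies in a limit plane $P_y$. There are no thin points, and at most two spiral points, over $P_y$.
\end{Pro}

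\begin{proof}
Let $L$ be a leaf containing one of the sheets over $\Gamma_y$, and set $\Lambda=\phi(L)$. By (X3), Lemma \ref{l:twin} applies.

Suppose that a thin point $z$ lies over $\Lambda$ or is an exit of $L$. Then $\Lambda$, or its smooth extension given by (d), touches $P_z$ without crossing it. So $\Lambda\subset P_z$. The punctured planes of Proposition \ref{p:thin} then contain circles about $\phi(y)$, contradicting (X3). Consequently, every point over $\Lambda$ is regular, and $\Lambda$ becomes complete after adding the images of at most two spiral points.

We show that $\Lambda$ is stable, working in its two-sided cover if necessary. Fix $a\in\Gamma_y\cap\Lambda$ near $\phi(y)$ and a compact connected domain $\Lambda_0\subset\Lambda$ containing $a$. Number the sheets of $\Delta_i$ over $a$ by height.

Let $c$ be a loop in $\Lambda_0$ at $a$. Since all points over $\Lambda_0$ are regular, there is $\tau>0$ so that, for large $i$, each sheet within $\tau$ of $a$ can be continued along $c$ and along its reverse. By the proof of (b), every regular point over $a$ lies in the limit of the $\Delta_i$. So, for small $\tau$, the continued sheet again belongs to $\Delta_i$. Continuation preserves the order of the sheets and is invertible. It therefore adds a constant, depending on $c$ and $i$, to their numbers.

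It follows that continuations along any two loops commute on sheets converging to $a$. Hence two consecutive such sheets extend as graphs over each compact subset of the maximal abelian cover of $\Lambda_0$. Their normalized separation converges to a positive Jacobi field on that cover. By (G6), $\Lambda_0$ is stable. Since $\Lambda_0$ was arbitrary, the completion of $\Lambda$ is stable, and so is a plane $P_y$.

The only points of $P_y\setminus\Lambda$ are images of spiral exits. A thin point $z$ over $P_y$ would give $P_z=P_y$, which was ruled out above. With (X2), this proves the last claim.
\end{proof}

\section{No mixing: The proof of Theorem \ref{t:thin}}

In this section $X$ has a thin point, and we rotate so that the limit planes are horizontal.

\begin{Pro}\label{p:flat}
The height $x_3$ is constant on each leaf.
\end{Pro}

\begin{proof}
Suppose that the heights of a leaf $L$ form an open interval $(a,b)$, and set $W=\{a<x_3<b\}$. There is no limit plane in $W$, since $L$ would cross it. In particular, $W\ne\RR^3$, and all points over $W$ are regular. By Propositions \ref{p:twin} and \ref{p:spiral}, no point over $W$ has a twin.

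It follows that $\phi$ embeds $L$ properly in $W$. Indeed, if a divergent sequence in $L$ had images converging in $W$, then a diagonal argument would give a non-regular point or a pair of twins over $W$. We identify $L$ with its image.

\smallskip\noindent\underline{Step 1: $L$ has no thin exit}.
Suppose that a path $\alpha$ in $L$ tends to a thin point $z$, say at height $a$. The end is not removable, by the maximum principle applied with $P_z$. So Lemma \ref{l:rem} gives deep points $x^k$ approaching the end. Spiral exits of $L$ can only lie at height $b$, by Proposition \ref{p:spiral}. Hence the balls of radius $KI(x^k)$ about $x^k$ lie in $L$ for large $k$. By Lemma \ref{l:neck}, $L$ contains necks $\gamma^k$ that converge to $z$ and have lengths going to zero. (We identify a neck in $M_i$ with its projection to $L$.)

Fix one of these, $\gamma^1$, close to $z$. Let $\gamma^\infty$ be a neck in $M_i$ shrinking to $z$, and let $k$ be large. By admissibility, one of $\gamma^1,\gamma^k,\gamma^\infty$ separates the other two. It is not $\gamma^\infty$, since $\gamma^1$ and $\gamma^k$ are joined in $L$. It is not $\gamma^1$, since $\gamma^k$ and $\gamma^\infty$ are joined by a very short path. So $\gamma^k$ separates $\gamma^1$ from the tail of $\alpha$.

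Let $F$ be the side of $\gamma^k$ in $L$ that contains $\gamma^1$. By Lemma \ref{l:conn}, the part of $L$ below any regular height under $\gamma^k$ is connected. It contains the tail of $\alpha$, so it misses $F$. Thus $\inf_Fx_3>a$.

Fix, independently of $k$, a compact arc $c$ in a regular level set $L\cap\{x_3=t\}$, and let $f>0$ be the vertical flux across $c$. For large $k$, the arc $c$ lies in $F$, and $\gamma^k$ is below height $t$. The surface $F\cap\{x_3\le t\}$ is proper in $\RR^3$, so it is parabolic by (G5). Hence $u=t-x_3$ is the limit of the harmonic functions $u_j$ on a compact exhaustion that equal $u$ on $\gamma^k$ and vanish on the rest of the boundary. The flux of $u_j$ across $c$ is at most its flux across $\gamma^k$. In the limit, $f\le\Length(\gamma^k)$. This is false for large $k$.

\smallskip\noindent\underline{Step 2: The contradiction}.
Let $Z\subset\partial W$ consist of the images of the exits of $L$ and the points near which the curvature of $L$ is unbounded. There is a non-regular point over each point of $Z$. If $Z$ is finite, then (G3) and the half-space theorem give a contradiction.

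So one boundary plane of $W$, say $\{x_3=a\}$, contains three points of $Z$. By Proposition \ref{p:spiral}, there is a thin point over this plane, and so no spiral point. With Step 1, this shows that $L$ has no exit at height $a$. Hence there are points $x^k\in L$ that converge to a point of this plane and have $|A|\to\infty$. We have $I(x^k)\to0$, since otherwise a diagonal sequence would give a spiral point over the plane. By Lemma \ref{l:neck}, $L$ contains a neck $\gamma$.

By Lemma \ref{l:conn}, one side $F$ of $\gamma$ contains $x^k$ for all large $k$, and the other side $F'$ has $\inf x_3>a$. We claim that $F$ is complete. If $b=\infty$, then $L$ has no exits at all. If $b<\infty$, it is enough to show that $\sup_Fx_3<b$. Otherwise, Lemma \ref{l:conn} at the top plane gives $\sup_{F'}x_3<b$. Then $F'$ is proper in $\RR^3$, lies in a slab, and has compact boundary. By (G5), it has quadratic area growth, so it has finitely many ends and finite total curvature. Its ends are planar, so $\gamma$ has no flux. This is impossible for a neck.

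By Lemma \ref{l:slab}, $F$ is proper in $\RR^3$. But the $x^k$ diverge in $F$ and converge in $\RR^3$.
\end{proof}

\begin{Pro}\label{p:nomix}
There are no spiral points.
\end{Pro}

\begin{proof}
Let $y$ be a spiral point. The limit of the disks $\Delta_i$ contains thick paths from $y$ to points above and below it. Since the height is locally constant at regular points, there is a spiral point in this limit at every nearby height. By (X3) and Proposition \ref{p:spiral}, these points form a Lipschitz curve, and $\Delta_i$ converges near $\phi(y)$ to the horizontal foliation. By (D5), the curve is vertical. Thus every spiral point lies on a vertical segment of spiral points, which is a Lipschitz path in $X$ by (X3). Such a column continues in each direction until it runs into a thin point.

No spiral point is at the height of a thin point. So the column through $y$ must end, say at a thin point $z$ below $y$. Let $y'$ be a point of the column very close to $z$. It is not a limit of $\epsilon$-sheet points, so it is deep. Hence the closed ball $\cB$ of radius $I(y')$ about $y'$ is thick. It lies above $P_z$, because a thick path cannot reach $P_z$ from outside it.

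Any other column through a point of $\cB$ continues upward to $P_y$, since there is no thin point at the heights in between. This gives a second spiral point over $P_y$, within distance $I(y')$ of $\phi(y)$. As $I(y')\le d(y',z)$, Proposition \ref{p:spiral} rules this out when $y'$ is close enough to $z$. So all spiral points in $\cB$ lie on our column.

A path in $\cB$ that leaves the column keeps its height until it returns, so it returns to the same point. Therefore a minimizing geodesic from $y'$ in $\cB$ consists of a piece of the column followed by a straight segment in a leaf. It is determined by its endpoint.

The shortest non-contractible loop at $y'_i$ consists of two minimizing geodesics with the same endpoints. We have just seen that they converge to the same thick path. So the loop is contractible for large $i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:thin}]
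All leaves are horizontal and there are no spiral points. By (C), there are no deep points. By Lemma \ref{l:rem}, every exit is a puncture. So each leaf completes to a plane.
\end{proof}

\begin{Cor}\label{c:geod}
If $X$ is admissible and has a thin point, then any two points in a component of $X$ are joined by only one minimizing geodesic.
\end{Cor}

\begin{proof}
Two such geodesics would contain two geodesic arcs that form a simple closed curve $S$. If $S$ were entirely thin, then three nearby points on it would contradict (T). So $S$ meets a leaf. A small circle about a puncture of this leaf is a limit of separating curves in $M_i$. Hence a path that leaves the closure of the leaf at a puncture can only return at the same puncture. As $S$ is simple, it lies in the closure of the leaf. This closure is a Euclidean plane, where geodesics are unique.
\end{proof}

\part{No branching, and the proofs of the main theorems}\label{p:end}

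\section{Ruling out tripods}

\begin{Pro}\label{p:tripod}
If $X$ is admissible, then there is no sequence of tripods of bounded size through the points $x_i$ of any $x\in X$.
\end{Pro}

\begin{proof}
Suppose that $\gamma^1,\gamma^2,\gamma^3\subset M_i$ form such a tripod; we omit the index $i$ on curves. By Lemma \ref{l:modeltripod}, $X$ has a thin point, so Theorem \ref{t:thin} applies.

A neck whose length does not go to zero is thick, so it converges to a closed curve in a punctured plane. Its flux then goes to zero, which is impossible. So each $\gamma^j$ shrinks to a thin point. Let $F^j$ be the side of $\gamma^j$ that does not contain the other two necks. The $F^j$ are disjoint.

\smallskip\noindent\underline{Step 1: A sheet beyond each neck}.
Rescale so that $\gamma^j$ has unit length. The new limit is admissible, and $\gamma^j$ is thick in it. By the previous paragraph, this limit has no thin point, so it is a model. By Lemma \ref{l:modeltripod}, we may call its top the part that lies in $F^j$. On bounded sets, $M_i\setminus F^j$ is then bounded above by a fixed height in the model. Choose a standard curve $\sigma^j\subset F^j$ well above this height, and let $\hat F^j\subset F^j$ be its closed upper side. Then:
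\begin{enumerate}
\item[($*$)] On each bounded set of the rescaled picture, the convex hull of $\hat F^j$ misses $M_i\setminus F^j$ for large $i$.
\end{enumerate}
Here we use that a model is connected, so that no other part of $M_i$, at bounded distance from the tripod in the original scale, enters the picture. By Proposition \ref{p:thin}, $\hat F^j$ contains graphs $T^j$ that converge in $X$ to a punctured plane.

\smallskip\noindent\underline{Step 2: Two linked curves}.
The $T^j$ are disjoint graphs over a large disk minus finitely many small holes. Fix a point $q$ of this disk that is far from the tripod and is not under a puncture. Relabel so that $T^1<T^2<T^3$ over $q$. Join the points of $T^1$ and $T^3$ over $q$ by a path $\beta\subset M_i\setminus F^2$ of bounded length, enlarging the disk so that $\beta$ lies over it. Close $\beta$ up by the vertical segment over $q$, to get a loop $\hat\beta$.

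Take the holes of $T^2$ to have a fixed radius $r$, much smaller than one and than their distance to $q$. With its holes filled in, $T^2$ separates the cylinder over the disk. So $\hat\beta$ crosses it an even number of times. The vertical segment crosses it once, and $\beta$ misses $T^2$. Hence the boundary $c$ of one of the holes links $\hat\beta$ mod $2$.

\smallskip\noindent\underline{Step 3: A shortest linked loop}.
Write $\hat F=\hat F^2$, $\gamma=\gamma^2$ and $\sigma=\sigma^2$. For $x\in\hat F$ near $c$, let $\lambda(x)$ be the length of the shortest loop in $\hat F$ at $x$ that links $\hat\beta$ mod $2$. All of the loops that we consider stay far from the vertical segment. For each $i$, the function $\lambda$ is locally bounded away from zero, and $\lambda\le7r$ on $c$. Moving repeatedly to nearby points where $\lambda$ is halved, we find $x_i\in\hat F$ within $14r$ of $c$ such that $\lambda_i=\lambda(x_i)\le7r$ and
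\begin{equation}\label{e:lambda}
\lambda\ge\lambda_i/2\quad\text{at all points of $\hat F$ within distance $\lambda_i$ of $x_i$}.
\end{equation}
Let $c_i$ be a shortest linked loop at $x_i$. It consists of two paths that are minimizing in $\hat F$, since a shortcut to its midpoint would split it into two shorter loops, one of them linked. Also, $\beta$ meets the convex hull of $c_i$.

By ($*$), the numbers $\lambda_i$ and $\dist_{M_i}(x_i,\gamma)$ cannot both be $O(\Length(\gamma))$. Rescale about $x_i$ so that $\lambda_i=1$, and call the admissible limit $X'$. Then $\gamma$ and $\sigma$ either shrink to a thin point of $X'$ or go to infinite distance from $x$.

In the second case, $X'$ still has a thin point. Indeed, $\beta$ gives a point of $X'$ outside the component of $x$. Moreover, $I(x)<\infty$, since otherwise $c_i$ would bound a disk in $\hat F$ and would not be linked. So Proposition \ref{p:ulsc} rules out that $X'$ has no thin point.

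In both cases, distances in $\hat F$ and in $M_i$ near $x_i$ differ by $o(1)$. So the two halves of $c_i$ converge to minimizing geodesics of $X'$ with the same endpoints. By Corollary \ref{c:geod}, these geodesics coincide. Joining corresponding points of the two halves by short paths in $\hat F$, we write $c_i$ as a sum of loops of length at most $1/4$. One of these links $\hat\beta$, contradicting \eqref{e:lambda}.
\end{proof}

In particular, each punctured plane in an admissible $X$ has at most two punctures, since three would give a tripod of bounded size.

\section{The proofs of Theorems \ref{t:str}, \ref{t:lam} and \ref{t:cy}}

\begin{proof}[Proof of Theorem \ref{t:str}]
Suppose that there are defects of size $s_i$ at points $y_i$ with $\varrho(y_i)>i\,s_i$. If there is a defect of at most half the current size, within $i/4$ times that size, move to it, and repeat. We move a total distance of at most $i\,s_i/2$. The process stops, since the sizes of defects are bounded below on compact sets. Rescale so that the last defect has size $2$ and is at the origin, and let $U_i$ be the intrinsic ball of radius $i/2$ about it. The limit $X$ is admissible.

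By Proposition \ref{p:tripod}, the defect is not a tripod. So it is a point $y$ with $I(y)=2$ for which (2) fails. If $X$ has no thin point, then it is a model with $\inf I\le\delta I(y)$, and Lemma \ref{l:unif} shows that $y_i$ is an $\epsilon$-sheet point. If $X$ has a thin point, then $y$ lies on a plane with at most two punctures, and again $y_i$ is an $\epsilon$-sheet point. Both are contradictions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lam}]
Let $U_i=\{\varrho>R\}$. By Theorem \ref{t:str}, the limit along any free ultrafilter is admissible.

Suppose first that, along some subsequence, there are bounded points $z_i$ with $\varrho(z_i)\to\infty$ and $I(z_i)\to0$. Pass to a further subsequence, and rotate, so that the sheets of Proposition \ref{p:thin} at $z_i$ converge to a horizontal plane. Then, for every free ultrafilter on this subsequence, Theorem \ref{t:thin} applies with horizontal planes. A thick point lies on a punctured plane, and a thin point is a puncture of one, by Proposition \ref{p:thin}. Each of these planes has at most two punctures, and there are no spiral points. This is (neck).

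Otherwise, $X$ has no thin point. It has a spiral point, since the curvature blows up. Now Proposition \ref{p:ulsc} gives (ulsc). The inclusions $B_r\cap\Sigma_i\subset\Sigma_i'$ hold because $X$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cy}]
Let $M$ be the surface; we may assume that it is not flat. Removing the interior of a compact domain leaves finitely many complete planar surfaces $F$, with compact boundary, in the interior of $M$. We must show that each is proper. Let $M'$ be their union.

Suppose that a divergent sequence $x_i\in M'$ converges in $\RR^3$ to a point $p$. By completeness, $\varrho(x_i)\to\infty$ in $M'$. Choose later terms $x_i'$ of the sequence with $\dist(x_i,x_i')\to\infty$. Form the admissible limit $X$ of the constant sequence $M'$. If $X$ has a thin point, then there is a limit plane through $p$, by Theorem \ref{t:thin} and Proposition \ref{p:thin}. If not, the same follows from (1) of Proposition \ref{p:ulsc}, applied to $x$ and $x'$.

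Off a discrete set, each such plane is a smooth limit of pieces of $M$. As $M$ is embedded, these planes are parallel, say horizontal, and the interior of $M$ does not cross them. If there is no such plane, then $M$ is proper. Otherwise, let $(a,b)\ne\RR$ be the interval of heights of the interior of $M$. None of the planes meets $W=\{a<x_3<b\}$, so each $F$ is proper in $W$. By Lemma \ref{l:slab}, each $F$ is proper in $\RR^3$.
\end{proof}

\appendix
\part{Appendices}

\section{Surfaces that are proper in an open slab}

\begin{Lem}[cf. \cite{MR1}]\label{l:conn}
Let $N$ be a minimal surface that is properly embedded in $\{0<x_3\le t\}$ and meets $\{x_3=t\}$ transversely along $\partial N$. If no component of $N$ is a plane, then $N$ is connected.
\end{Lem}

\begin{proof}
Each component has $\inf x_3=0$. Otherwise it would be proper in $\RR^3$, and (G5) or the half-space theorem would make $x_3$ constant on it.

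Suppose that $N_1$ and $N_2$ are two components. Each separates the open slab; let $\Omega$ be the region between them. Using $N_1$ and $N_2$ as barriers \cite{MY}, minimize area mod $2$ in $\overline\Omega$ with the boundaries of a compact exhaustion of $N_1$. A subsequence converges to a two-sided stable surface $\Gamma$, properly embedded in $\{0<x_3\le t\}$, with $\partial\Gamma\subset\{x_3=t\}$. It meets every arc in $\overline\Omega$ from $N_1$ to $N_2$. There are such arcs at arbitrarily small heights, so $\Gamma$ has points of arbitrarily small height.

By (G6) and the gradient estimate, $\Gamma$ is locally a graph with small gradient over the horizontal plane below some height $\tau>0$. By the covering argument of \cite[lemmas 1.4 and 1.5]{MR1}, each component of $\Gamma\cap\{x_3\le\tau\}$ is a graph, and so is proper in $\RR^3$. As in the first paragraph, $x_3$ is constant on it. Thus $\Gamma$ contains a horizontal plane in the open slab, and $N_1$ crosses this plane. This is a contradiction.
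\end{proof}

\begin{Lem}\label{l:slab}
Let $F$ be a complete, connected, embedded minimal surface with finite genus and compact boundary. If $F$ lies in an open slab or half-space $W$ and is proper in $W$, then $F$ is proper in $\RR^3$.
\end{Lem}

\begin{proof}
We may assume that $F$ is not a plane. By Lemma \ref{l:conn}, for each compact subset of $F$, at most one component of its complement comes arbitrarily close to a given boundary plane of $W$. So all but at most two ends of $F$ have a representative with compact boundary that stays away from $\partial W$. Such a representative is proper in $\RR^3$, so it has countably many ends by (G5). Countably many of these representatives cover all of those ends, since the space of ends is second countable. Hence $F$ has countably many ends, and (G4) applies.
\end{proof}

\section{Flux in a garage}\label{a:garage}

We complete the proof of Lemma \ref{l:modeltripod}. Suppose that $X$ is a garage, and that $\gamma\subset M_i$ is a simple closed curve of length at most $\ell$, in a bounded set, that does not separate the top from the bottom. We show that $\Flux(\gamma)\to0$.

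Let $F$ be the side of $\gamma$ that contains neither the top nor the bottom. Fix $\rho\ge2D$ so that $\gamma$ lies inside the vertical cylinder of radius $\rho$ about the line midway between the columns. Let $f_k$ be the outward flux across the circle where $E_k$ meets this cylinder, and let $J$ be the set of $k$ for which this circle lies in $F$. These circles have heights in an interval of length at most $\ell+2$. By Stokes' theorem,
\[
\Flux(\gamma)=\pm\sum_{k\in J}f_k .
\]
We need three facts about the indices in this range of heights.

\begin{enumerate}
\item \emph{Sums of consecutive $f_k$ are $o(1)$.} Each $f_k$ is $o(1)$, and $f_k=\Flux(\sigma_k)-\Flux(\sigma_{k-1})$. So the sign in $\Flux(\sigma_k)=\pm2D\nu+o(1)$ does not depend on $k$, and the sums telescope.

\item \emph{$\sum|f_{k+1}-f_k|\le C(\ell+2)/\log(\rho/D)+o(1)$.} Let $w_k$ be the separation between $E_k$ and $E_{k+1}$ over a fixed point of the circle. Divided by $w_k$, the separation converges to a positive harmonic function outside the disk of radius $D$. By the Harnack inequality, the flux of such a function is at most $C/\log(\rho/D)$. The gradients of the graphs go to zero, so
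\[
|f_{k+1}-f_k|\le\big(C/\log(\rho/D)+o(1)\big)\,w_k
\]
uniformly in $k$. Now sum over $k$.

\item \emph{$J$ is a union of at most $C(1+\ell/D)$ disjoint progressions of the form $\{a,a+2,\dots,b\}$.} The vertical plane midway between the columns meets $M_i$ in arcs that join $E_k$ to $E_{k+2}$. These arcs are at intrinsic distance at least $D/4$ from each other. If exactly one of $k$ and $k+2$ is in $J$, then $\gamma$ meets the corresponding arc.
\end{enumerate}

For each progression in (3),
\[
2\sum_{k=a,a+2,\dots,b}f_k=\sum_{k=a}^{b+1}f_k+\sum_{k=a,a+2,\dots,b}(f_k-f_{k+1}).
\]
So (1)--(3) give $\lim|\Flux(\gamma)|\le C(\ell+2)/\log(\rho/D)$. Letting $\rho\to\infty$ completes the proof.

\begin{thebibliography}{MPR5}

\bibitem[Al]{Al} W. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972), 417--491.

\bibitem[CM2]{CM2} T. H. Colding and W. P. Minicozzi II, The space of embedded minimal surfaces of fixed genus in a 3-manifold II; Multi-valued graphs in disks, Ann. of Math. 160 (2004), 69--92.

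\bibitem[CM4]{CM4} \bysame, The space of embedded minimal surfaces of fixed genus in a 3-manifold IV; Locally simply connected, Ann. of Math. 160 (2004), 573--615.

\bibitem[CM5]{CM5} \bysame, The space of embedded minimal surfaces of fixed genus in a 3-manifold V; Fixed genus, Ann. of Math. 181 (2015), 1--153.

\bibitem[CM6]{CM6} \bysame, The Calabi--Yau conjectures for embedded surfaces, Ann. of Math. 167 (2008), 211--243.

\bibitem[Co]{Co} P. Collin, Topologie et courbure des surfaces minimales proprement plong\'ees de $\RR^3$, Ann. of Math. 145 (1997), 1--31.

\bibitem[CKMR]{CKMR} P. Collin, R. Kusner, W. H. Meeks III and H. Rosenberg, The topology, geometry and conformal structure of properly embedded minimal surfaces, J. Differential Geom. 67 (2004), 377--393.

\bibitem[HM]{HM} D. Hoffman and W. H. Meeks III, The strong halfspace theorem for minimal surfaces, Invent. Math. 101 (1990), 373--377.

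\bibitem[LR]{LR} F. J. L\'opez and A. Ros, On embedded complete minimal surfaces of genus zero, J. Differential Geom. 33 (1991), 293--300.

\bibitem[Me]{Me} W. H. Meeks III, Regularity of the singular set in the Colding--Minicozzi lamination theorem, Duke Math. J. 123 (2004), 329--334.

\bibitem[MPR1]{MPR1} W. H. Meeks III, J. P\'erez and A. Ros, Properly embedded minimal planar domains, Ann. of Math. 181 (2015), 473--546.

\bibitem[MPR2]{MPR2} \bysame, Local removable singularity theorems for minimal laminations, J. Differential Geom. 103 (2016), 319--362.

\bibitem[MPR3]{MPR3} \bysame, The local picture theorem on the scale of topology, J. Differential Geom. 109 (2018), 509--565.

\bibitem[MPR4]{MPR4} \bysame, Structure theorems for singular minimal laminations, J. Reine Angew. Math. 763 (2020), 271--312. Numbering as in arXiv:1602.03197.

\bibitem[MPR5]{MPR5} \bysame, The embedded Calabi--Yau conjecture for finite genus, Duke Math. J. 170 (2021), 2891--2956. Numbering as in arXiv:1806.03104.

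\bibitem[MR1]{MR1} W. H. Meeks III and H. Rosenberg, The uniqueness of the helicoid, Ann. of Math. 161 (2005), 727--758.

\bibitem[MR2]{MR2} \bysame, The minimal lamination closure theorem, Duke Math. J. 133 (2006), 467--497.

\bibitem[MY]{MY} W. H. Meeks III and S. T. Yau, The existence of embedded minimal surfaces and the problem of uniqueness, Math. Z. 179 (1982), 151--168.

\bibitem[Pe]{Pe} G. Perelman, The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

\bibitem[Sc]{Sc} R. Schoen, Estimates for stable minimal surfaces in three-dimensional manifolds, Ann. of Math. Studies 103 (1983), 111--126.

\end{thebibliography}

\end{document}
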